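\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\bg}{\mathbf g}
\newcommand{\bu}{\mathbf u}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1 }\nopagebreak}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Independence of directions]{Two directions on flat surfaces are independent unless a M\"obius map relates them}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a joint Birkhoff theorem for Teichm\"uller rays issuing from arbitrary flat surfaces. Let the directions of two rays move along a $C^{1+\alpha}$ curve. At almost every point of the curve the rays equidistribute independently, except where the curve meets one of countably many M\"obius graphs determined by the surfaces. This extends to any number of rays, at all speeds simultaneously, and it can fail for a generic $C^1$ curve. The proofs use the strong law of large numbers and the classification of invariant measures on products of strata due to Brown, Eskin, Filip and Rodriguez Hertz.
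\end{abstract}
\maketitle

\section{Introduction}

\head{Flat surfaces and directions.}
By a flat surface we mean a compact translation surface of area one, and by a stratum the space of such surfaces with prescribed cone angles. The group $G=SL(2,\R)$ acts on every stratum. Put
\[
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
r_\theta=\begin{pmatrix}\cos\theta&\sin\theta\\-\sin\theta&\cos\theta\end{pmatrix},
\]
and let $P$ be the group generated by the $g_t$ and the $u_s$. We index directions on a surface $x$ by $s\in\R$. The Teichm\"uller ray in direction $s$ is $\{g_tu_sx\}_{t\ge0}$. If $s=\tan\theta$, this ray is asymptotic to $g_tr_\theta x$ after multiplication by a fixed diagonal matrix, so either parametrization can be used.

\head{Affine measures.}
By \cite{EM,EMM}, the orbit closure $\cM=\overline{Gx}$ is the support of a natural ergodic $G$-invariant probability measure $\nu$, its affine measure. Chaika and Eskin \cite[Theorem 1.1]{CE} proved that for \emph{every} $x$ and almost every $s$,
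\begin{equation}\label{eq:CE}
\frac1T\int_0^T\delta_{g_tu_sx}\,dt\longrightarrow\nu .
\end{equation}

\head{Pairs of rays.}
Let $x_1,x_2$ be flat surfaces, with orbit closures $\cM_i$ and affine measures $\nu_i$. They may coincide, or lie in different strata. We call $(s_1,s_2)$ \emph{jointly generic} if
\begin{equation}\label{eq:pair}
\frac1T\int_0^T\delta_{(g_tu_{s_1}x_1,\;g_tu_{s_2}x_2)}\,dt
\end{equation}
converges to $\nu_1\otimes\nu_2$. We study what happens when the second direction is a function of the first. For instance, the two directions might be equal, make a fixed angle, or be linked by a law of refraction.

There is an algebraic obstruction to joint genericity. For a matrix $h=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ of determinant $\pm1$, put $m_h(s)=(b+sd)/(a+sc)$. Up to a diagonal matrix, direction $s$ on $hx_2$ and direction $m_h(s)$ on $x_2$ give asymptotic rays. Let $G$ act diagonally on products of strata, and define
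\[
\cC(x_1,x_2)=\bigl\{m_h:\ \overline{G(x_1,hx_2)}\ne\overline{Gx_1}\times\overline{Ghx_2}\bigr\}.
\]
For example, if both surfaces are the square torus, this set contains $PGL(2,\mathbb Q)$. No point on the graph of a member of $\cC(x_1,x_2)$ is jointly generic.

\head{A joint version of the Birkhoff ergodic theorem.}
Our main result says that, along curves, there is no other obstruction. Throughout, $I$ is an interval and $0<\alpha\le1$.

\begin{theorem}\label{thm:main}
For any flat surfaces $x_1,x_2$, the set $\cC(x_1,x_2)$ is countable. Let $f\in C^{1+\alpha}(I)$ have nowhere vanishing derivative. Then for almost every $s\in I$ the averages \eqref{eq:pair} with $(s_1,s_2)=(s,f(s))$ converge, and the limit is as follows.
\begin{itemize}
\item[\rm I.] If $f(s)\ne m(s)$ for all $m\in\cC(x_1,x_2)$, the limit is $\nu_1\otimes\nu_2$.
\item[\rm II.] Otherwise, up to a diagonal matrix acting on the second factor, it is the affine measure of $\overline{G(x_1,hx_2)}$, for some $h$ with $m_h\in\cC(x_1,x_2)$ and $m_h(s)=f(s)$.
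\end{itemize}
\end{theorem}

\begin{remark*}
If $f$ is analytic and not M\"obius, then $(s,f(s))$ is jointly generic for almost every $s$, whatever the two surfaces are. No Diophantine condition is imposed on them, so the theorem applies to unfoldings of arbitrary rational polygons.
\end{remark*}

\begin{remark*}
The conclusion at $s$ involves only the number $f(s)$. It therefore holds for any function that agrees with functions as in the theorem off sets of arbitrarily small measure. Strictly monotone convex functions are an example.
\end{remark*}

\head{Several rays, at different speeds.}

\begin{theorem}\label{thm:speeds}
Let $x_1,\dots,x_k$ be flat surfaces with affine measures $\nu_i$, and let $f_1,\dots,f_k\in C^{1+\alpha}(I)$ have nowhere vanishing derivatives. For almost every $s\in I$ the following holds for all $a_1,\dots,a_k>0$. We have
\[
\frac1T\int_0^T\delta_{(g_{a_1t}u_{f_1(s)}x_1,\,\dots,\,g_{a_kt}u_{f_k(s)}x_k)}\,dt\longrightarrow\nu_1\otimes\dots\otimes\nu_k
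\]
if and only if there are no $i\ne j$ and $m\in\cC(x_i,x_j)$ with $a_i=a_j$ and $f_j(s)=m(f_i(s))$.
\end{theorem}

\head{The regularity of the curve.}
One cannot take $\alpha=0$.

\begin{theorem}\label{thm:C1}
Let $x_1=x_2$ be the square torus. For a residual set of $f\in C^1([0,1])$ with $f'>0$, almost every $s$ has both of the following properties: $f(s)\ne m(s)$ for all $m\in\cC(x_1,x_2)$, and $(s,f(s))$ is not jointly generic.
\end{theorem}

\head{Products of strata.}
Write $H_i$ for the real cohomology of the $i$-th surface relative to its singularities. Write $\Omega_i$ for the intersection form, pulled back from absolute cohomology. Period coordinates describe a point of a product of strata by two classes $\xi,\eta\in\bigoplus H_i$, the real and imaginary parts of the periods. They satisfy $\Omega_i(\xi,\eta)=1$ for each $i$. Our main external input is the following.

\begin{theorem}[\cite{BEFR}; local form from \cite{Ba}]\label{thm:prod}
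Let $\nu$ be an ergodic $P$-invariant probability measure on a product of $k$ strata.
\begin{itemize}
\item[\rm(a)] The measure $\nu$ is $G$-invariant. It is a smooth measure on its support $\cN$, which is a properly immersed submanifold.
\item[\rm(b)] Near each point of an open, invariant, conull subset $\cN^{\reg}\subset\cN$, the set $\cN$ is a product of quadrics
\[
\prod_b\{(\xi,\eta)\in V_b\times V_b:\ \Omega_b(\xi,\eta)=1\}.
\]
Here $b$ runs over the blocks of a partition of $\{1,\dots,k\}$, $V_b$ is a subspace of $\bigoplus_{i\in b}H_i$, and $\Omega_b$ is an alternating form on $V_b$.
\item[\rm(c)] There are only countably many such measures, and every $G$-orbit closure is the support of one of them.
\end{itemize}
\end{theorem}

Parts (a) and (c) are in \cite[\S1.3]{BEFR}, which also records that the statements of \cite[\S\S2--3]{EMM}, including countability, hold for products. Part (b) is derived from (a) in \cite[Appendix A]{Ba}. We call these measures affine and write $\nu=\nu_\cN$.

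\head{Earlier work.}
Fr\k{a}czek, Shi and Ulcigrai \cite{FSU} and Khalil \cite{Kh} proved pointwise theorems for curves in homogeneous spaces, using the method of \cite{CE}. Following Shah \cite{Sh}, Yang \cite{Ya} studied expanding translates of analytic curves under the action of a product of groups $SO(n,1)$. M\"obius maps appear as the obstruction there too. The constraints linking the components of an orbit closure in a product of strata were studied by Chen and Wright \cite{CW}.

When $f$ is M\"obius, the curve is essentially a single diagonal horocycle, and Theorem~\ref{thm:main} can be obtained by running the proof in \cite{CE} with the results of \cite{BEFR}. The new case is that of a curve which lies in no diagonal orbit.

\begin{remark*}
Our results concern time averages and Lebesgue-typical parameters, and they give no rate. They are statements about renormalization. We do not prove that the translation flows in two jointly generic directions are disjoint.
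\end{remark*}

\subsection{Outline of the proofs}
We cut the parameter interval dyadically. The renormalized curve then becomes a random walk on the product, with an error of size $2^{-\alpha n}$ at step $n$. As in \cite{CE} and \cite{BQ}, the strong law of large numbers shows that limit measures are $P$-invariant. By Theorem~\ref{thm:prod} they are combinations of affine measures.

It remains to decide when a proper affine submanifold $\cN$ receives mass. The usual tool is a function on which the walk has negative drift, as in \cite{EMM,BQ}. Our errors are transverse to the diagonal orbits, so they destroy the drift very close to $\cN$. We show instead that there is a dichotomy. Either $\cN$ receives no mass, or the ray converges to $\cN$ exponentially fast. In the second case the periods satisfy an exact linear equation, and this equation forces $f$ to agree with a M\"obius map.

\subsection{Applications}

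\subsubsection{Multiple averages}
Take all $x_i$ equal and $f_i(s)=s$ in Theorem~\ref{thm:speeds}.

\begin{corollary}
For every flat surface $x$ and almost every $\theta$, the following holds for all $0<a_1<\dots<a_k$ and all continuous compactly supported $\phi_1,\dots,\phi_k$:
\[
\lim_{T\to\infty}\frac1T\int_0^T\prod_{i=1}^k\phi_i(g_{a_it}r_\theta x)\,dt=\prod_{i=1}^k\int\phi_i\,d\nu .
\]
\end{corollary}

\subsubsection{Directions at a fixed angle}
Rotations act on directions by M\"obius maps. Since $\cC(x,x)$ is countable, we obtain:

\begin{corollary}
Fix a flat surface $x$. For all but countably many angles $\varphi$, the pair $(g_tr_\theta x,\,g_tr_{\theta+\varphi}x)$ equidistributes with respect to $\nu\otimes\nu$ for almost every $\theta$.
\end{corollary}

\subsubsection{Maps that preserve Diophantine behavior}
Let $\ell(x)$ be the length of the shortest saddle connection on $x$. The function $t\mapsto\ell(g_tu_sx)$ records how well the direction $s$ is approximated by saddle connections.

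\begin{corollary}
Let $f$ be as in Theorem~\ref{thm:main}. Suppose that
\[
\sup_{t\ge0}\,\bigl|\log\ell(g_tu_sx_1)-\log\ell(g_tu_{f(s)}x_2)\bigr|<\infty
\]
for a positive measure set of $s$. Then $f$ agrees with a member of $\cC(x_1,x_2)$ on a set of positive measure. If $f$ is analytic, it is M\"obius.
\end{corollary}

Indeed, $\cM_1$ is not compact. So $\log\ell(y_1)-\log\ell(y_2)$ is unbounded on $\cM_1\times\cM_2$, and such pairs of directions cannot be jointly generic.

\section{Random walks}\label{sec:walk}

\subsection{Conventions}
Let $\iota=\operatorname{diag}(1,-1)$. Then $\iota g_t=g_t\iota$, $\iota u_s=u_{-s}\iota$ and $m_{h\iota}=-m_h$. Replacing $(x_i,f_i)$ by $(\iota x_i,-f_i)$ if necessary, we assume $f_i'>0$. The statements are local in $s$, so we take $I=[0,1]$.

As in \cite{EM,BEFR}, we replace each stratum by a finite cover which is a manifold. Equidistribution upstairs implies equidistribution downstairs. By comparing dimensions, an orbit closure fills the product upstairs if and only if it does so downstairs. We use repeatedly that, by the Howe--Moore theorem, every ergodic $G$-invariant probability measure is ergodic for $u_1$, and that a product of such measures is ergodic for the diagonal action.

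We use the continuous norm of \cite{AGY},
\[
\|v\|_x=\sup_\gamma\frac{|v(\gamma)|}{|\operatorname{hol}_x(\gamma)|},
\]
where $\gamma$ runs over the saddle connections of $x$. On a product we take the maximum over the factors, and $d$ denotes the resulting path metric. The cohomology of $gx$ is identified with that of $x$. The definition gives three facts:
\begin{itemize}
\item $\|v\|_{gx}\le\|g\|\,\|v\|_x$ for a fixed class $v$;
\item the map $x\mapsto gx$ is $\|g\|^2$-Lipschitz;
\item $d(gx,x)\le C\|g-1\|$ for $g$ near the identity.
\end{itemize}

\subsection{The walk associated with a curve}
We work in the setting of Theorem~\ref{thm:speeds}. Rescale time so that $\max a_i=1$, and let $J=\{i:a_i=1\}$. Let $\bg_t$ act by $g_{a_it}$ on the $i$-th factor. Let $\bu_r$ act by $u_r$ on the factors in $J$ and trivially on the others. Then $\bg_t\bu_r=\bu_{e^{2t}r}\bg_t$. Put
\[
\tau_i=-\tfrac12\log f_i',\qquad z_i(s)=g_{\tau_i(s)}u_{f_i(s)}x_i,\qquad z=(z_1,\dots,z_k).
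\]
The factors $g_{\tau_i(s)}$ commute with the flow and preserve $\nu_i$. So it suffices to study the orbit $\bg_tz(s)$.

A matrix computation gives
\[
g_{at}z_i(s')=g_{\tau_i(s')-\tau_i(s)}\,u_{r'}\,g_{at}z_i(s),\qquad
r'=e^{2at}\,\frac{f_i(s')-f_i(s)}{f_i'(s)} .
\]
Let $\alpha'$ be the minimum of $\alpha$ and the numbers $1-a_i$ with $i\notin J$. If $0\le r\le1$ and both $s$ and $s+re^{-2t}$ lie in $I$, it follows that
\begin{equation}\label{eq:shear}
d\bigl(\bg_tz(s+re^{-2t}),\ \bu_r\bg_tz(s)\bigr)\le Ce^{-2\alpha't}.
\end{equation}

Regard $I$ as a probability space, and let $\cF_n$ be generated by the dyadic intervals of length $2^{-n}$. Put
\[
t_n=\tfrac n2\log2,\quad s_n=2^{-n}\lfloor2^ns\rfloor,\quad \rho_n=2^n(s-s_n),\quad Z_n=\bg_{t_n}z(s_n).
\]
Then $Z_n$ is $\cF_n$-measurable, while $\rho_n$ is uniform on $[0,1]$ and independent of $\cF_n$. By \eqref{eq:shear},
\begin{align}
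d(\bg_{t_n}z(s),\ \bu_{\rho_n}Z_n)&\le C\,2^{-\alpha'n},\label{eq:track}\\
d(Z_{n+N},\ \bu_j\bg_{t_N}Z_n)&\le C_N2^{-\alpha'n},\qquad j=\lfloor2^N\rho_n\rfloor.\label{eq:step}
\end{align}

We need the strong law in the following form.

\begin{lemma}\label{lem:slln}
Let $X_n$ be uniformly bounded and $\cF_{n+N}$-measurable, with $\mathbb E[X_n\mid\cF_n]=0$. For each $\epsilon>0$, the probability that $|\sum_{n<T}X_n|>\epsilon T$ is at most $Ce^{-cT}$. The constants depend only on $\epsilon$, $N$ and the bound. In particular $\sum_{n<T}X_n=o(T)$ almost surely.
\end{lemma}

\begin{proof}
Apply Azuma's inequality on each residue class modulo $N$, and then the Borel--Cantelli lemma.
\end{proof}

\begin{lemma}\label{lem:inv}
For almost every $s$ the following holds for all speeds with $\max a_i=1$. Every weak-$*$ limit point of $\frac1T\int_0^T\delta_{\bg_tz(s)}\,dt$ is a probability measure with marginals $\nu_i$, invariant under all $\bg_t$ and $\bu_r$. If all the speeds equal $1$, then $\frac1T\sum_{n<T}\delta_{Z_n}$ has the same limit points.
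\end{lemma}

\begin{proof}
The maps $f_i$ are local diffeomorphisms. So by \eqref{eq:CE} each coordinate equidistributes for almost every $s$. This gives the marginals and excludes loss of mass. Invariance under $\bg_t$ is clear.

Let $\phi$ be Lipschitz and compactly supported, and let $\Delta$ be a dyadic interval. Lemma~\ref{lem:slln} applies to
\[
X_n=\phi(Z_n)\bigl(1_\Delta(\rho_n)-|\Delta|\bigr).
\]
For fixed $J$, this is a $Cn$-Lipschitz function of the speeds. The exponential bound can be summed over a grid of speeds of mesh $T^{-2}$. Hence, almost surely, $\sum_{n<T}X_n=o(T)$ for all speeds at once. We impose this for all $\Delta$ and a countable dense family of $\phi$.

Take a subsequence along which the averages of $\delta_{Z_n}$ converge to a measure $\mu_0$. By the previous paragraph, the averages of $\delta_{(Z_n,\rho_n)}$ converge to $\mu_0\otimes\mathrm{Leb}$. Then \eqref{eq:step} gives, for every $N$,
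\[
\mu_0=2^{-N}\sum_{0\le j<2^N}(\bu_j\bg_{t_N})_*\mu_0 .
\]
So $\mu_0$ and $(\bu_1)_*\mu_0$ differ by at most $2^{1-N}$ in total variation. Therefore $\mu_0$ is $\bu_1$-invariant. By \eqref{eq:track}, the corresponding time averages converge to
\begin{equation}\label{eq:avg}
\mu=\frac1{t_1}\int_0^{t_1}(\bg_t)_*\mu_1\,dt,\qquad\text{where}\quad \mu_1=\int_0^1(\bu_r)_*\mu_0\,dr .
\end{equation}
The measure $\mu_1$ is invariant under every $\bu_r$, and hence so is $\mu$. Every limit point of the time averages arises in this way.

Now let all the speeds equal $1$. By Theorem~\ref{thm:prod}, $\mu$ is a countable combination of affine measures. This is also its ergodic decomposition for the horocycle flow, and for $u_1$. By uniqueness of ergodic decomposition in \eqref{eq:avg}, almost every $(g_t)_*\mu_1$ is a combination of the same measures. So $\mu_1$ is $G$-invariant and equals $\mu$. The same argument with $u_1$ then gives $\mu_0=\mu$.
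\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\subsection{Joinings}
Call an affine measure on a product a \emph{joining} if its marginals are the $\nu_i$. Call it \emph{proper} if it differs from $\bigotimes\nu_i$. We use the same words for its support.

\begin{lemma}\label{lem:join}
Let $\cN$ be a proper joining.
\begin{itemize}
\item[\rm(a)] For some $i\ne j$, its marginal on the factors $i,j$ is not $\nu_i\otimes\nu_j$.
\item[\rm(b)] Suppose $k=2$. Near each point of $\cN^{\reg}$ there is a subspace $V\subset H_1\oplus H_2$ such that $\cN$ consists of the pairs with $\xi,\eta\in V$. Moreover
\begin{equation}\label{eq:area}
\Omega_1|_V=\Omega_2|_V .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Consider the local model of Theorem~\ref{thm:prod}(b). Suppose all blocks are singletons. The $i$-th quadric lies in $\cM_i$ and has positive $\nu_i$-measure, so it has full dimension. Then $\nu_\cN$ is not singular with respect to $\bigotimes\nu_i$. By ergodicity the two are equal, a contradiction.

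So some block $b$ contains indices $i\ne j$. Both $\Omega_i$ and $\Omega_j$ equal $1$ on an open piece of the quadric $\Omega_b=1$. By homogeneity, $\Omega_i=\Omega_b=\Omega_j$ on $V_b$. This proves (b).

Let $V'$ be the projection of $V_b$ to $H_i\oplus H_j$. Since $\Omega_i=\Omega_j$ on $V'$, it does not contain the direct sum of the subspaces defining local sheets of $\cM_i$ and $\cM_j$. So the pairs with periods in $V'$ form a $\nu_i\otimes\nu_j$-null set. They have positive measure for the marginal, which proves (a).
\end{proof}

For the rest of this section $k=2$, both speeds are $1$, and $\alpha'=\alpha$. We allow general $f_1,f_2$. Theorem~\ref{thm:main} is the case in which $f_1$ is affine.

We identify the cohomology of every point of $Gx_1\times Gx_2$ with the fixed space $H=H_1\oplus H_2$ of $(x_1,x_2)$. There are countably many joinings, each covered by countably many charts, and changes of marking are integral. So only countably many subspaces $V\subset H$ can arise from Lemma~\ref{lem:join}(b).

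For a row vector $p=(p',p'')$, write $px_i=p'\xi_i+p''\eta_i\in H_i$. Then
\begin{equation}\label{eq:det}
\Omega_i(px_i,qx_i)=\det\begin{pmatrix}p\\q\end{pmatrix}.
\end{equation}

\begin{lemma}\label{lem:unique}
Let $V\subset H$ satisfy \eqref{eq:area}, and let $h\in G$. Suppose that the periods of $(x_1,hx_2)$ lie in $V$. If $(px_1,qx_2)\in V$, then $q=ph$.
\end{lemma}

\begin{proof}
Subtracting $(px_1,phx_2)\in V$ gives $(0,(q-ph)x_2)\in V$. By \eqref{eq:area}, this vector is $\Omega_2$-orthogonal to $V$, and so to both periods of $hx_2$. Now \eqref{eq:det} gives $q-ph=0$.
\end{proof}

\begin{lemma}\label{lem:count}
The set $\cC(x_1,x_2)$ is countable. If $m\in\cC(x_1,x_2)$, no pair $(s,m(s))$ is jointly generic.
\end{lemma}

\begin{proof}
Using $\iota$, it is enough to consider $m=m_h$ with $h\in G$. The orbit closure $\cN$ of $(x_1,hx_2)$ is a proper joining. The point $(x_1,hx_2)$ lies in $\cN^{\reg}$, since that set is open and invariant. So its periods lie in one of countably many subspaces $V$. By Lemma~\ref{lem:unique}, $V$ determines $h$.

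For the second statement write $u_sh=\bar u\,D\,u_{m(s)}$, with $\bar u$ lower unipotent and $D$ diagonal. Since $g_t\bar ug_{-t}\to1$, the ray $(g_tu_sx_1,\,Dg_tu_{m(s)}x_2)$ converges to $\cN$. But $\cN$ is a proper closed subset of $\cM_1\times\cM_2$.
\end{proof}

\subsection{The drift away from a proper joining}
Fix a proper joining $\cN$.

\begin{lemma}\label{lem:drift}
There is $\kappa>0$ with the following property. For each $\epsilon>0$ there are an integer $N$, a compact set $K\subset\cN^{\reg}$ with $\nu_\cN(K)>1-\epsilon$, and an open neighborhood $O$ of $K$ in the product of strata, such that
\[
2^{-N}\sum_{0\le j<2^N}\log\frac{d(u_jg_{t_N}y,\cN)}{d(y,\cN)}\ge\kappa N\qquad\text{for all }y\in O\setminus\cN .
\]
\end{lemma}

\begin{proof}
We first describe the normal bundle. At $y\in\cN^{\reg}$, let $H_i^0\subset H_i$ be the $\Omega_i$-orthogonal complement of $\xi_i$ and $\eta_i$. Put $H^0=H_1^0\oplus H_2^0$ and $\mathfrak g=\mathfrak{sl}(2,\R)$. The tangent space to the product of strata is
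\[
\mathfrak g\oplus\mathfrak g\oplus(\R^2\otimes H^0).
\]
By \eqref{eq:area}, $V$ is the direct sum of the span of $\xi,\eta$ and $V^0=V\cap H^0$. So the tangent space to $\cN$ is the sum of the diagonal copy of $\mathfrak g$ and $\R^2\otimes V^0$. The normal bundle is therefore
\[
\mathfrak g\oplus(\R^2\otimes W),\qquad W=H^0/V^0 .
\]
An element $g$ acts on it by $\operatorname{Ad}(g)\oplus(g\otimes A(g,y))$, where $A$ is the Kontsevich--Zorich cocycle.

The Lyapunov exponents of $A$ on $H^0$ lie in $(-1,1)$. This is Forni's theorem \cite[Theorem 0.2]{Fo} on absolute cohomology, and the remaining exponents are zero. Choose $0<\lambda<1$ larger than all their absolute values.

Let $0<\delta<\min(\epsilon/5,(1-\lambda)/20)$. Choose a compact set $K_0\subset\cN^{\reg}$ of measure greater than $1-\delta^2$. Write $t=t_N$ and $r=j2^{-N}$, so that $u_jg_t=g_tu_r$. Say that $j$ is \emph{good} for $y$ if the three points $y$, $u_ry$, $g_tu_ry$ lie in $K_0$ and
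\[
\|A(g_t,u_ry)^{-1}\|\le e^{\lambda t}\quad\text{on }H^0 .
\]
For large $N$, invariance of $\nu_\cN$ and the Oseledets theorem show that each $j$ fails to be good with probability at most $4\delta^2$. So there is a compact set $K$ of measure greater than $1-5\delta$ on which all but a proportion $\delta$ of the $j$ are good.

Let $w=(Y,a,b)$ be a unit normal vector at $y\in K$, with $Y\in\mathfrak g$ and $a,b\in W$. Two of the components of $u_rw$ are
\[
Y_{12}+r(Y_{22}-Y_{11})-r^2Y_{21}\qquad\text{and}\qquad a+rb .
\]
Together they form a polynomial in $r$ of degree at most two. Its coefficients determine $w$, because $Y$ has trace zero. So for large $N$ one of the two components has norm at least $c=c(\delta,K_0)>0$, for all but a proportion $\delta$ of the $j$.

If $j$ is also good, then $g_t$ multiplies the first component by $e^{2t}$. It multiplies the norm of the second by at least $e^{(1-\lambda)t}$. Thus
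\[
\log\|g_tu_rw\|\ge(1-\lambda)t-C(\delta,K_0)
\]
for all but a proportion $2\delta$ of the $j$. For the remaining $j$ the Lipschitz bound gives $\log\|g_tu_rw\|\ge-2t-C$. For large $N$ the average over $j$ is therefore at least $(1-\lambda)t_N/2$.

Finally, $\cN$ is an embedded smooth submanifold near $K$ and near its images under the finitely many maps $u_jg_{t_N}$. In these neighborhoods the distance to $\cN$ is given to first order by the quotient norm of the normal displacement. So the lemma holds on a small neighborhood $O$ of $K$, with $\kappa=(1-\lambda)t_1/4$.
\end{proof}

\subsection{A dichotomy}
Put
\[
\Delta(y)=-\log d(y,\cN),\qquad \Delta_n=\Delta(Z_n),\qquad \beta=\alpha/4 .
\]
The error in \eqref{eq:step} is $o(e^{-2\beta n})$. Since $\cN$ is invariant and $G$ acts by Lipschitz maps, there is an absolute constant $C_0$ such that
\begin{equation}\label{eq:lip}
|\Delta_{n+1}-\Delta_n|\le C_0\qquad\text{if $n$ is large and }\Delta_n\le2\beta n .
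\end{equation}

Given $\epsilon$, take $N,K,O$ from Lemma~\ref{lem:drift}, and fix an integer $M$. Call a large integer $n$ \emph{active} if $Z_n\in O$ and $M<\Delta_n\le\beta n$. This event is $\cF_n$-measurable. On it, \eqref{eq:step} and Lemma~\ref{lem:drift} give
\[
\mathbb E[\Delta_{n+N}-\Delta_n\mid\cF_n]\le-\kappa N+o(1).
\]
On this event the increment is bounded by $C_0N$, by \eqref{eq:lip}. So Lemma~\ref{lem:slln} shows that for almost every $s$,
\begin{equation}\label{eq:sum}
\sum_{\substack{p\le n<q\\ n\text{ active}}}(\Delta_{n+N}-\Delta_n+\kappa N)\le o(q)\qquad\text{uniformly in }p<q .
\end{equation}

From now on $s$ satisfies Lemma~\ref{lem:inv}. It also satisfies \eqref{eq:sum} for every proper joining, every rational $\epsilon>0$ and every $M$. Almost every $s$ does so. A \emph{limit measure} will mean a limit point as in Lemma~\ref{lem:inv}. The marginals $\nu_i$ are $P$-ergodic, so every limit measure is a countable combination of joinings.

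\begin{proposition}\label{prop:dich}
Either $\nu_1\otimes\nu_2$ is the only limit measure, or there are a proper joining $\cN$ and $\gamma>0$ such that $\nu_\cN$ is the only limit measure and
\begin{equation}\label{eq:trap}
d(g_tz(s),\cN)=O(e^{-\gamma t}).
\end{equation}
\end{proposition}

\begin{proof}
Suppose the first alternative fails. Among the proper joinings that occur in some limit measure, choose one, $\cN$, of least dimension. Any other joining that gives mass to $\cN$ is contained in it and has smaller dimension. Hence every limit measure $\mu$ satisfies
\begin{equation}\label{eq:restr}
\mu|_\cN=\mu(\cN)\,\nu_\cN .
\end{equation}

\emph{Step 1. Either $\Delta_n>\beta n/2$ for all large $n$, or $\Delta_n\le\beta n$ for all large $n$.}

If not, there are arbitrarily large $p<q$ with
\[
\Delta_p\le\beta p/2,\qquad\Delta_q>\beta q,\qquad\beta n/2<\Delta_n\le\beta n\quad(p<n<q).
\]
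By \eqref{eq:lip},
\[
\sum_{p\le n<q}(\Delta_{n+N}-\Delta_n)=N(\Delta_q-\Delta_p)+O(N^2)\ge N\beta q/2-O(N^2).
\]
An inactive $n$ between $p$ and $q$ has $\Delta_n>\beta n/2$ and $Z_n\notin O$. By \eqref{eq:restr}, every limit measure gives the closed set $\cN\setminus O$ mass at most $\epsilon$. So the integers $n$ with these two properties have upper density at most $\epsilon$.

Together with \eqref{eq:sum}, this bounds the same sum above by $C_0N\epsilon q+o(q)$. We get a contradiction when $\epsilon<\beta/(2C_0)$.

\emph{Step 2. The second case of Step 1 does not occur.}

Suppose it does. Take a limit measure $\mu$ with $c=\mu(\cN)>0$. We compute densities along a sequence of times $T$ for which the averages of $\delta_{Z_n}$ converge to $\mu$. Given $\epsilon$, and hence $N$, choose $M$ so large that the closed set
\[
B=\{\Delta\ge M-2C_0N\}
\]
has $\mu(B)<c+\epsilon$. The open set $O\cap\{\Delta>M\}$ contains $K$. So the active integers have lower density at least $c(1-\epsilon)$. It follows that the inactive integers with $Z_n\in B$ have upper density at most $2\epsilon$.

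Put $D_n=\max(\Delta_n,M-C_0N)$. By \eqref{eq:lip}, for large $n$ the increment $D_{n+N}-D_n$ behaves as follows:
\begin{itemize}
\item it equals $\Delta_{n+N}-\Delta_n$ if $n$ is active;
\item it vanishes if $Z_n\notin B$;
\item it is at most $C_0N$ in all cases.
\end{itemize}
Since $D_n$ is bounded below, the sum of these increments up to time $T$ is bounded below. Dividing by $NT$ and using \eqref{eq:sum}, we obtain
\[
0\le-\kappa c(1-\epsilon)+2C_0\epsilon .
\]
This is false for small $\epsilon$, because $\kappa$ does not depend on $\epsilon$.

So $\Delta_n>\beta n/2$ for all large $n$. By \eqref{eq:track} this gives \eqref{eq:trap}. Every limit measure is then carried by $\cN$, and equals $\nu_\cN$ by \eqref{eq:restr}.
\end{proof}

\subsection{Rays that converge to a joining}
Let
\[
p_i(s)=f_i'(s)^{-1/2}\,(1,f_i(s))
\]
be the first row of $g_{\tau_i(s)}u_{f_i(s)}$. The real part of the periods of $z(s)$ is
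\[
v(s)=(p_1(s)x_1,\ p_2(s)x_2)\in H .
\]
For each proper joining $\cN$, fix a period chart $Q$ in which $\cN$ is described by a single subspace, as in Lemma~\ref{lem:join}(b). Fix also an open set $Q'$ that meets $\cN$ and is relatively compact in $Q$.

\begin{lemma}\label{lem:exact}
In the second case of Proposition~\ref{prop:dich}, there are a subspace $V\subset H$ and times $\sigma_l\to\infty$ such that $g_{\sigma_l}z(s)\in Q'$ and the subspace describing $\cN\cap Q$ is identified with $V$ at each of these times. Moreover $v(s)\in V$.
\end{lemma}

\begin{proof}
The ray equidistributes with respect to $\nu_\cN$. So we can choose times $\sigma_l\to\infty$ of visits to $Q'$ with $0<\sigma_{l+1}-\sigma_l=o(\sigma_l)$.

For large $l$, join $g_{\sigma_l}z(s)$ to $\cN$ by a path in $Q$ of length $O(e^{-\gamma\sigma_l})$. Its image under $g_{\sigma_{l+1}-\sigma_l}$ has length at most $e^{-\gamma\sigma_l+o(\sigma_l)}$. This image starts in $Q'$, so it stays in $Q$, and it ends on $\cN$. The flow carries the subspace describing $\cN$ at a point to the subspace describing it at the image point. Hence the subspaces of $H$ obtained at times $\sigma_l$ and $\sigma_{l+1}$ agree. Call their common value $V$.

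The real part of the periods of $g_{\sigma_l}z(s)$ is $e^{\sigma_l}v(s)$. Its distance from $V$, in the norm at $g_{\sigma_l}z(s)$, is $O(e^{-\gamma\sigma_l})$. Passing to the norm at $z(s)$ multiplies lengths by at most $e^{\sigma_l}$. So $v(s)$ lies within $O(e^{-\gamma\sigma_l})$ of $V$ in a fixed norm. Let $l\to\infty$.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm:main}}
For each pair $(\cN,V)$, let $S$ be the set of $s$ for which Lemma~\ref{lem:exact} produces this pair. There are countably many such sets. We may therefore discard those that consist of one point.

Suppose $S$ contains distinct points $s',s''$. Let $B_i$ be the matrix with rows $p_i(s')$ and $p_i(s'')$. It is invertible, because $f_i$ is injective. Since $v(s'),v(s'')\in V$, equations \eqref{eq:area} and \eqref{eq:det} give $\det B_1=\det B_2$. So $h=B_1^{-1}B_2$ lies in $G$.

The two periods of $(x_1,hx_2)$ are linear combinations of $v(s')$ and $v(s'')$. They therefore lie in $V$. By Lemma~\ref{lem:unique},
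\[
p_2(s)=p_1(s)h\qquad\text{for every }s\in S .
\]
In particular $f_2(s)=m_h(f_1(s))$ on $S$.

Fix $s\in S$ and put $g=g_{\tau_1(s)}u_{f_1(s)}$. The matrices $gh$ and $g_{\tau_2(s)}u_{f_2(s)}$ have the same first row. So they differ by a lower unipotent matrix on the left, and the rays $g_tg(x_1,hx_2)$ and $g_tz(s)$ are asymptotic.

At time $\sigma_l$, for $l$ large, the first ray is in $Q$ and has periods in $V$. Hence it lies in $\cN$. It also equidistributes with respect to $\nu_\cN$, because the second ray does. Thus
\[
\overline{G(x_1,hx_2)}=\cN\qquad\text{and}\qquad m_h\in\cC(x_1,x_2).
\]

We have shown that almost every $s$ is of one of two kinds. Either $g_tz(s)$ equidistributes with respect to $\nu_1\otimes\nu_2$, or it equidistributes in $\overline{G(x_1,hx_2)}$ for some $h$ with $m_h\in\cC(x_1,x_2)$ and $f_2(s)=m_h(f_1(s))$. By Lemma~\ref{lem:count}, no point on the graph of a member of $\cC(x_1,x_2)$ is of the first kind. Removing the factors $g_{\tau_i(s)}$ gives I and II. \qed

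\section{Proof of Theorem~\ref{thm:speeds}}

The condition is necessary by Lemma~\ref{lem:count}.

For sufficiency, take $s$ such that Lemma~\ref{lem:inv} holds for every nonempty subset of the indices, and the conclusion of the previous section holds for every pair of indices. This is a set of full measure, and it does not depend on the speeds.

We argue by induction on $k$. Let $\mu$ be a limit point of the time averages of $\bg_tz(s)$, and let $J$ be the set of indices of maximal speed.

The marginal of $\mu$ on the factors in $J$ is $P$-invariant by Lemma~\ref{lem:inv}. By hypothesis and the previous section, its marginal on each pair $i\ne j$ in $J$ is $\nu_i\otimes\nu_j$. These pair marginals are $P$-ergodic, so each ergodic component has the same ones. Lemma~\ref{lem:join}(a) then shows that the marginal on $J$ is
\[
\nu_J=\bigotimes_{i\in J}\nu_i .
\]

By induction, the marginal on the remaining factors is $\bigotimes_{i\notin J}\nu_i$. Disintegrate $\mu$ over those factors. Since $\bu_1$ preserves $\mu$ and acts trivially on them, the conditional measures are $u_1$-invariant. Their average is $\nu_J$, which is ergodic for $u_1$. So almost all of them equal $\nu_J$, and $\mu=\nu_1\otimes\dots\otimes\nu_k$. \qed

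\section{Proof of Theorem~\ref{thm:C1}}

We work in $G/SL(2,\Z)$ with $x=\Z^2$, and $d$ is now induced by a right-invariant Riemannian metric on $G$. Let $\mathcal D$ be the Baire space of $f\in C^1([0,1])$ with $f'>0$. Put $\tau=-\frac12\log f'$.

Fix $m\in\cC(x,x)$ and $n\ge1$. The set of $f$ that agree with $m$ on a set of measure at least $1/n$ is closed. It is nowhere dense, because the sets $\{f+c=m\}$ are disjoint for different constants $c$. So the first property in the theorem holds on a residual set.

For the second property, define
\[
E_T(f,s)=\frac1T\int_0^T\min\bigl(1,\ d(g_tu_sx,\ g_{t+\tau(s)}u_{f(s)}x)\bigr)\,dt .
\]
Let $\mathcal U_n$ be the set of $f\in\mathcal D$ with $\int_0^1E_T(f,s)\,ds<2^{-n}$ for some $T>n$. This set is open. If $f\in\bigcap_n\mathcal U_n$, then for almost every $s$ we have $E_T(f,s)\to0$ along a sequence $T\to\infty$. Such a pair $(s,f(s))$ is not jointly generic. It remains to show that $\mathcal U_n$ is dense.

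Start with a smooth $f\in\mathcal D$. After adding a small constant, Theorem~\ref{thm:main} shows that $(s,f(s))$ is jointly generic for almost every $s$. Fix a small $\epsilon>0$. For almost every $s$ there are then arbitrarily large $t$, and elements $\gamma\in SL(2,\Z)$ and $b\in G$ with $\|b-1\|<\epsilon$, such that
\[
g_tu_s\gamma=b\,g_{t+\tau(s)}u_{f(s)} .
\]
Multiply on the left by $u_r$ and compare first rows. This gives
\[
m_\gamma(s+re^{-2t})=f(s)+e^{-2t}f'(s)\,m_b(r).
\]
On $[-1,1]$ the map $m_b$ is $O(\epsilon)$-close to the identity in $C^1$. So, for large $t$, on the interval $L=[s-e^{-2t},s+e^{-2t}]$ we have
\[
|m_\gamma-f|\le C\epsilon|L|,\qquad|m_\gamma'-f'|\le C\epsilon,
\]
where $C$ depends only on $f$.

By Vitali's covering theorem, finitely many disjoint intervals $L$ of this kind cover $[0,1]$ up to a set of measure $\epsilon$. Let $\gamma_L$ be the matrix attached to $L$. Choose smooth cutoffs $0\le\chi_L\le1$ supported in $L$, equal to $1$ on all but a proportion $\sqrt\epsilon$ of $L$, with $|\chi_L'|\le C/(\sqrt\epsilon\,|L|)$. Put
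\[
\tilde f=f+\sum_L\chi_L\,(m_{\gamma_L}-f).
\]
Then $\|\tilde f-f\|_{C^1}\le C\sqrt\epsilon$.

Suppose $\tilde f=m_\gamma$ near $s$, and put $\tilde\tau=-\frac12\log\tilde f'$. Then $g_{\tilde\tau(s)}u_{\tilde f(s)}$ and $\pm u_s\gamma$ have the same first row. Since $\pm\gamma$ fixes $x$, the two rays in the definition of $E_T(\tilde f,s)$ are asymptotic. By dominated convergence,
\[
\limsup_{T\to\infty}\int_0^1E_T(\tilde f,s)\,ds\le\epsilon+\sqrt\epsilon .
\]
Hence $\tilde f\in\mathcal U_n$ for small $\epsilon$, and $\mathcal U_n$ is dense. \qed

\end{document}
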